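\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Lie}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Dtop}{D^{\mathrm{top}}}

\title[Cyclotomic multiple zeta values at levels with two prime factors]
{On cyclotomic multiple zeta values\\ at levels with two prime factors}
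\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motivic fundamental groupoid of $\Gm\setminus\mu_N$
generates the category of cyclotomic mixed Tate motives of level $N$ whenever
$N=2^aM$ or $N=3^aM$ with $a\geq1$ and $M\leq5$, extending theorems of Deligne
and Hirose. In particular, the motivic multiple zeta values of levels $6$,
$10$, $12$ and $15$ attain the Deligne--Goncharov dimension bound in every
weight.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The cyclotomic multiple zeta values of level $N$ are the convergent sums
\[
  \sum_{0<m_1<\cdots<m_r}
  \frac{\zeta_1^{m_1}\cdots\zeta_r^{m_r}}{m_1^{k_1}\cdots m_r^{k_r}},
  \qquad \zeta_1,\ldots,\zeta_r\in\mu_N .
\]
They are periods of the motivic fundamental groupoid of $\Gm\setminus\mu_N$,
constructed by Deligne and Goncharov \cite{DG}. This groupoid lives in the
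category $\MT_N$ of those mixed Tate motives over $\Q(\mu_N)$ whose Kummer
subquotients have their classes in the subspace of
$\Q(\mu_N)^\times\otimes\Q$ spanned by the numbers $1-\zeta$,
$1\neq\zeta\in\mu_N$.

A basic problem is to decide when the groupoid generates $\MT_N$, or
equivalently, when the motivic Galois group of $\MT_N$ acts faithfully on it.
Following \cite{Hirose}, we call this property $P(N)$. The following is known.

\begin{theorem}[Deligne, Brown, Hirose; Goncharov]\label{thm:known}
The property $P(N)$ holds for $N=2,3,4,8$ \cite{Deligne}, for $N=1$
\cite{Brown}, and for all powers of $2$ and of $3$ \cite{Hirose}. It fails if
$N\geq5$ is prime \cite{Goncharov}.
\end{theorem}

None of the positive cases has two distinct prime factors. (Deligne's theorem
for $N=6$ concerns the smaller category of everywhere unramified motives.)
For levels with several prime factors the question is raised in
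\cite{Zhao,Glanois}, and at level $6$ there are extensive computations
motivated by Feynman integrals \cite{Broadhurst,HSS}. We settle it for five
infinite families.

\begin{theorem}\label{thm:main}
The property $P(N)$ holds if $N$ is one of the numbers
\[
  3\cdot2^a,\qquad 5\cdot2^a,\qquad 2\cdot3^a,\qquad 4\cdot3^a,\qquad
  5\cdot3^a\qquad(a\geq1).
\]
\end{theorem}

The list begins with $N=6,10,12,15,18,20,24,36,40,45,48$.

\begin{corollary}\label{cor:periods}
For $N$ as in Theorem~\ref{thm:main}, the motivic cyclotomic multiple zeta
values of level $N$ span the ring of effective motivic periods of $\MT_N$. The
dimension $d_n$ of their span in weight $n$ is given by
\[
  \sum_{n\geq0}d_nX^n=\frac1{1-(\varphi(N)/2+2)X+X^2}.
\]
For $N=6,10,15$, every period of a mixed Tate motive over $\Z[1/N]$ is a
$\Q[(2\pi i)^{-1}]$-linear combination of cyclotomic multiple zeta values of
level $N$.
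\end{corollary}

For $N=6$ one obtains the predicted dimensions $1,3,8,21,55,\ldots$, the
Fibonacci numbers of even index.

Two ideas in the proof come from earlier work. Passing to the lowest depth,
keeping only one coset of roots of unity and reducing modulo $2$ or $3$ is the
method of Deligne \cite{Deligne}. Controlling the generators of weight one by
a nilpotence argument modulo this prime is due to Hirose \cite{Hirose}, and
Proposition~\ref{prop:drop} is a version of that argument. With a second prime
factor these ideas do not suffice: one or two generators act by derivations
that cannot be neglected, and relations can appear in the reduction. We remove
those generators by Lazard elimination, choose a separate lattice for the
resulting brackets, and reduce the problem to a statement about matrices of
size at most five.

\begin{remark}
Theorems~\ref{thm:known} and \ref{thm:main} decide $P(N)$ for all $N\leq13$.
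We do not obtain a classification of all levels, and $N=14$ is the first one
left open. Some restriction is necessary, since $P(N)$ fails for
$N=17\cdot2^a$ and $N=13\cdot3^a$, see Remark~\ref{rem:failure}.
\end{remark}

\subsection*{Declaration of AI usage}
This paper, including its proofs, was written by an AI model. No step relies
on a computer calculation.

\section{Recollections on the motivic Lie algebra}\label{sec:background}

\subsection{The Ihara bracket}
Let $N\geq3$ and identify $\mu_N$ with $G=\Z/N$. In the free Lie algebra over
$\Q$ on letters $x$ and $y_g$, $g\in G$, let $\mathfrak g$ be the ideal
generated by the $y_g$. It is graded by the \emph{weight}, the number of all
letters, and by the \emph{depth}, the number of letters $y_g$. For
$p\in\mathfrak g$ let $p^{(g)}$ be the image of $p$ under $x\mapsto x$,
$y_h\mapsto y_{h+g}$, and define a derivation by
\[
  D_p(x)=0,\qquad D_p(y_g)=[y_g,p^{(g)}].
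\]
We equip $\mathfrak g$ with the Ihara bracket
\[
  \{p,p'\}=[p,p']+D_p(p')-D_{p'}(p).
\]
It respects both gradings, and $D_{\{p,p'\}}=[D_p,D_{p'}]$.

\subsection{Distributions}
For $n\geq1$ let $V_n$ be the space of functions $c\colon G\to\Q$ such that
\begin{align}
  c(-g)&=(-1)^{n-1}c(g),\label{eq:parity}\\
  c(dg)&=d^{\,n-1}\sum_{h:\ dh=dg}c(h)\qquad(d\mid N).\label{eq:dist}
\end{align}
For $n=1$ we impose \eqref{eq:dist} only when $dg\neq0$, and we require
$c(0)=0$. The relations \eqref{eq:dist} for prime $d$ imply the others. We
regard $V=\bigoplus_nV_n$ as a subspace of $\mathfrak g$ by sending $c\in V_n$
to $\sum_gc(g)\ad_x^{n-1}y_g$.

The Galois group of $\MT_N$ for the canonical fibre functor is
$\Gm\ltimes U_N$, with $U_N$ prounipotent. Let $\mathfrak u_N$ be the graded
Lie algebra of $U_N$, and let $\nu(N)$ be the number of primes dividing $N$.

\begin{theorem}[Deligne--Goncharov]\label{thm:DG}
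The Lie algebra $\mathfrak u_N$ is free, with $\varphi(N)/2+\nu(N)-1$
generators in weight one and $\varphi(N)/2$ generators in each higher weight.
Its action on the canonical de Rham path from $0$ to $1$ defines a graded Lie
algebra homomorphism $\iota\colon\mathfrak u_N\to\mathfrak g$. The depth one
component of $\iota$ induces an isomorphism
$\mathfrak u_N/[\mathfrak u_N,\mathfrak u_N]\to V$.
\end{theorem}

\begin{proof}[Reference]
See \cite[Sections~2 and 5 and Th\'eor\`eme~6.8]{DG}. The last assertion is
also recalled, in dual form, in \cite[Section~3]{Hirose}.
\end{proof}

\subsection{Free Lie algebras}
We write $\Lie(E)$ for the free Lie algebra on a vector space $E$. We use two
facts, valid over any field \cite{Reutenauer}.
\begin{enumerate}[label=(L\arabic*)]
\item (Lazard elimination.) The ideal generated by $E$ in
$\Lie(\langle\xi\rangle\oplus E)$ is the free Lie algebra on
$\bigoplus_{k\geq0}\ad_\xi^kE$, and each $\ad_\xi^k$ is injective on $E$.
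\item Let $I$ be a subalgebra of a free Lie algebra. A family in $I$ which is
linearly independent modulo $[I,I]$ satisfies no nontrivial Lie relation.
\end{enumerate}
For (L2), note that $I$ is free by the Shirshov--Witt theorem, and consider
the terms of smallest length with respect to free generators of $I$.

Theorem~\ref{thm:main} will be deduced from the following algebraic statement.

\begin{theorem}\label{thm:free}
For $N$ as in Theorem~\ref{thm:main}, the homomorphism
$\Lie(V)\to\mathfrak g$ extending the inclusion of $V$ is injective.
\end{theorem}

\section{Restriction to a coset}\label{sec:coset}

From now on $N=\ell^aM$ with $a\geq1$ and
\[
  (\ell,M)\in\{(2,3),\ (2,5),\ (3,2),\ (3,4),\ (3,5)\}.
\]
Put $q=\ell^{a-1}$, $C=\Z/q$, $J=\Z/M$ and $\Omega=C\times J$, and write
$G=\Z/\ell^a\times J$. A function $c$ on $G$ gives two functions on $\Omega$,
\[
  c^1(s,j)=c(1+\ell s,j),\qquad c^0(s,j)=c(\ell s,j).
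\]
Since $\ell\leq3$, every unit of $\Z/\ell^a$ has the form $\pm(1+\ell s)$. If
$c$ satisfies \eqref{eq:parity}, its values $c(r,j)$ at units $r$ are
therefore values of $c^1$, up to sign.

\subsection{A quotient of the Ihara algebra}
In the free Lie algebra on $x$ and $y_\omega$, $\omega\in\Omega$, let
$\mathfrak f$ be the ideal generated by the $y_\omega$. It is free on the
letters $y_{m,\omega}=\ad_x^my_\omega$, $m\geq0$. For a function $f$ on
$\Omega$ put $\langle f\rangle_m=\sum_\omega f(\omega)y_{m,\omega}$, and let
$D_m(f)$ be the derivation of $\mathfrak f$ that commutes with $\ad_x$ and
satisfies
\[
  D_m(f)\,y_\omega
  =\sum_{\omega'}f(\omega'-\omega)[y_\omega,y_{m,\omega'}].
\]
Note that $D_0(f)$ does not depend on $f(0,0)$. For an even function $u$ on
$J$ put $D[u]=D_0(f)$, where $f(0,j)=u(j)$ and $f(s,j)=0$ for $s\neq0$. Thus
\begin{equation}\label{eq:Du}
  D[u]\,y_{(s,j)}=\sum_{j'}u(j'-j)[y_{(s,j)},y_{(s,j')}].
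\end{equation}

Let $\mathfrak s=\mathfrak f\rtimes\Der(\mathfrak f)$, with bracket
\[
  [(p,D),(p',D')]=([p,p']+Dp'-D'p,\ [D,D']).
\]
Substitute $y_{(s,j)}$ for $y_{(1+\ell s,j)}$ and zero for the other $y_g$. The
kernel of this substitution is stable under all $D_p$. Sending $p$ to its image
together with the derivation induced by $D_p$ hence defines a Lie algebra
homomorphism $\theta\colon\mathfrak g\to\mathfrak s$. For $c\in V_n$,
\begin{equation}\label{eq:theta}
  \theta(c)=\bigl(\langle c^1\rangle_{n-1},\,D_{n-1}(c^0)\bigr).
\end{equation}

\subsection{The exceptional generators}
For $c\in V_1$ put $u_c(j)=c(0,qj)$. Relation \eqref{eq:dist} with $g=(0,j)$
and with $d=q$ and $d=\ell q$ gives, for $j\neq0$,
\begin{equation}\label{eq:sums}
  \sum_{s\in C}c^0(s,j)=u_c(j),
  \qquad
  \sum_{r\in(\Z/\ell^a)^\times}c(r,j)=u_c(\ell j)-u_c(j).
\end{equation}

Let $\tau$ be the function that is $1$ at the points $(0,j)$, $j\neq0$, and
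zero elsewhere, except that $\tau(0,2)=2$ if $M=4$. One reads off from
\eqref{eq:parity} and \eqref{eq:dist} that $\tau\in V_1$. Moreover
$u_\tau(j)=\tau(0,j)$ and
\[
  \theta(\tau)=(0,D[u_\tau]).
\]
If $M\leq4$, then $u_c$ is a multiple of $u_\tau$ for every $c\in V_1$. This
follows from \eqref{eq:parity} and, for $M=4$, from $c(0,2)=c(0,1)+c(0,3)$.

If $M=5$ we need a second element. Let $u$ be the indicator function of
$\{\pm1\}\subset J$. Let $\gamma(1)=-1$, $\gamma(2)=1$ and $\gamma(j)=0$
otherwise. Since $\ell$ is not a square modulo $5$,
\begin{equation}\label{eq:gamma}
  \gamma(j)+\gamma(-j)=u(\ell j)-u(j).
\end{equation}
Writing $\delta_g$ for the indicator function of $g\in G$, set
\begin{equation}\label{eq:eps}
  \varepsilon=\sum_ju(j)\,\delta_{(0,qj)}
  +\sum_{k=0}^{a-1}\sum_j\gamma(j)
   \bigl(\delta_{\ell^k(1,j)}+\delta_{-\ell^k(1,j)}\bigr).
\end{equation}

\begin{lemma}
We have $\varepsilon\in V_1$ and $u_\varepsilon=u$.
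\end{lemma}

\begin{proof}
Only \eqref{eq:dist} needs an argument. Let $d_*$ be the linear map
$\delta_g\mapsto\delta_{dg}$. We must show that $d_*\varepsilon=\varepsilon$ on
$dG\setminus\{0\}$ for $d=\ell$ and $d=5$. The sum over $k$ telescopes, and by
\eqref{eq:gamma}
\[
  \varepsilon-\ell_*\varepsilon
  =\sum_j\gamma(j)\bigl(\delta_{(1,j)}+\delta_{-(1,j)}\bigr).
\]
This vanishes on $\ell G$. Next, $\varepsilon$ vanishes on
$5G=\Z/\ell^a\times\{0\}$, and $5_*\varepsilon=2\delta_0$ because
$\sum_j\gamma(j)=0$.
\end{proof}

Define graded subspaces $V'\subset V''\subset V$ by
\[
  V'=\{c\in V_1:u_c=0\}\oplus\bigoplus_{n\geq2}V_n,
  \qquad
  V''=\begin{cases}V',&M\leq4,\\ \Q\varepsilon\oplus V',&M=5.\end{cases}
\]
Then $V=\Q\tau\oplus V''$ in all cases.

\subsection{Brackets with \texorpdfstring{$\tau$}{tau}}
Let $W_n\supset V_n$ be the space of functions on $G$ that satisfy
\eqref{eq:parity}, and \eqref{eq:dist} for $d=\ell$. If $n=1$ we impose the
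latter relation only when $\ell g\notin\{0\}\times J$. The space $W_n$ is
stable under
\[
  c\longmapsto\tilde c,\qquad \tilde c(r,j)=c(r,j)-c(r,0).
\]
For $c\in W_n$ define a function $c^\flat$ on $\Omega$ as follows. If $n\geq2$,
then $c^\flat=c^0$. If $n=1$, then $c^\flat(s,j)=c^0(s,j)$ for $s\neq0$, and
the values at $s=0$ are determined by
\begin{equation}\label{eq:flat}
  \sum_{s\in C}c^\flat(s,j)=0\qquad(j\in J).
\end{equation}
Put
\[
  X(c)=\bigl(\langle c^1\rangle_{n-1},\,D_{n-1}(c^\flat)\bigr)\in\mathfrak s.
\]
With the convention $u_c=0$ for $n\geq2$, equations \eqref{eq:theta} and
\eqref{eq:sums} give
\begin{equation}\label{eq:theta-X}
  \theta(c)=X(c)+(0,D[u_c])\qquad(c\in V_n).
\end{equation}

\begin{lemma}\label{lem:commute}
For every $c\in V_n$ we have
$[\theta(\tau),\theta(c)]=[\theta(\tau),X(\tilde c)]$.
\end{lemma}

\begin{proof}
Let $u'$ be an even function on $J$, and let $f$ be a function on $\Omega$ that
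does not depend on $j$. We claim that
\begin{equation}\label{eq:commute}
  D[u']\langle f\rangle_m=0,\qquad [D[u'],D_m(f)]=0.
\end{equation}
By \eqref{eq:Du} and antisymmetry, $D[u']$ kills the sums
$\Sigma_s=\sum_jy_{(s,j)}$, and hence all $\ad_x^m\Sigma_s$. This gives the
first equation. For fixed $s$, the subalgebra generated by the $y_{(s,j)}$ is
stable under $D[u']$. On it $D_m(f)$ is given by $p\mapsto[p,\phi_s]$, where
$\phi_s$ is a linear combination of the $\ad_x^m\Sigma_{s'}$. Since
$D[u']\phi_s=0$, the two derivations commute on all $y_\omega$. Both commute
with $\ad_x$, so the second equation follows.

By \eqref{eq:commute}, $\theta(\tau)$ commutes with $X(c-\tilde c)$. It also
commutes with $(0,D[u_c])$. For $M\leq4$ this holds because $u_c$ is a multiple
of $u_\tau$. For $M=5$ it follows from \eqref{eq:commute}, since
$D[u_\tau]=D_0(f)$ with $f$ the indicator function of $\{0\}\times J$. Now use
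\eqref{eq:theta-X}.
\end{proof}

\section{Reduction modulo \texorpdfstring{$\ell$}{l}}\label{sec:reduction}

\subsection{The degree of a function}
Let $\Lambda=\Z_{(\ell)}$ and $e=q-1$. For $0\leq i\leq e$ the function
$\beta_i(s)=\binom si\bmod\ell$ on $\Z$ has period $q$. These functions form a
basis of $\F_\ell^C$. The \emph{degree} of $f\in\F_\ell^C$ is the largest $i$
such that $\beta_i$ occurs in $f$, and $\deg0=-\infty$. Let $T$ denote
translation by $1$. Since $(T-1)\beta_i=\beta_{i-1}$, with $\beta_{-1}=0$,
\[
  \deg f<d\iff(T-1)^df=0\qquad(d\geq0).
\]
From $\sum_{s=0}^{e}\binom si=\binom q{i+1}$ we also see that
\begin{equation}\label{eq:top}
  \text{the coefficient of $\beta_e$ in $f$ is }\sum_{s\in C}f(s).
\end{equation}
A function $f\colon\Omega\to\F_\ell$ has a unique expansion
$f(s,j)=\sum_i\beta_i(s)w_i(j)$. Its degree is the largest $i$ with
$w_i\neq0$, and this $w_i\in\F_\ell^J$ is its \emph{leading coefficient}. For a
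$\Lambda$-valued function these terms refer to its reduction.

\subsection{The size of the derivations}

\begin{proposition}\label{prop:drop}
Let $c\in W_n$, and suppose that $c^1$ is $\Lambda$-valued. Then $c^\flat$ is
$\Lambda$-valued. If $c^1$ is nonzero modulo $\ell$, then
$\deg c^\flat<\deg c^1$.
\end{proposition}

\begin{proof}
The values $c(r,j)$ at units $r$ lie in $\Lambda$.

Let $n\geq2$, and let $b$ be the smallest $\ell$-adic valuation of a value of
$c^0$. Relation \eqref{eq:dist} gives $b\geq n-1+\min(b,0)$. Hence $b\geq1$, so
that $c^\flat=c^0$ vanishes modulo $\ell$.

Let $n=1$. By \eqref{eq:dist} and induction on the valuation of $r$, we have
$c(r,j)\in\Lambda$ for all $r\neq0$. Thus $c^\flat$ is $\Lambda$-valued. We now
work modulo $\ell$. By \eqref{eq:flat} and \eqref{eq:top} we have
$\deg c^\flat<e$, so we may assume that $0\leq\deg c^1<e$. Put
$d=\max(\deg c^1,\deg c^\flat)$. Then $q-d\geq2$.

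Let $F$ be the function on $G$ that agrees with $c$ outside $\{0\}\times J$ and
satisfies $F^0=c^\flat$. Relation \eqref{eq:dist} says that
\begin{equation}\label{eq:trace}
  c^\flat(s,\ell j)=\sum_{r\equiv s\ (\mathrm{mod}\ q)}F(r,j)
\end{equation}
for $s\neq0$. The restriction of $F(\cdot,j)$ to any residue class
$r_0+\ell C$, regarded as a function on $C$, has degree at most $d<e$. By
\eqref{eq:top} both sides of \eqref{eq:trace} therefore sum to zero over $s$.
Hence \eqref{eq:trace} holds for $s=0$ as well.

The same bound on the restrictions shows that $F(\cdot,j)$ is killed by
\[
  (T^\ell-1)^{d+1}=(T-1)^{\ell(d+1)}.
\]
The right side of \eqref{eq:trace}, pulled back to $\Z/\ell^a$, is obtained
from $F(\cdot,j)$ by applying
\[
  1+T^q+\cdots+T^{(\ell-1)q}=(T-1)^{(\ell-1)q}.
\]
Finally $(\ell-1)(q-d)\geq2(\ell-1)\geq\ell$, that is,
$d+(\ell-1)q\geq\ell(d+1)$. So $(T-1)^d$ kills $c^\flat$. Thus
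$\deg c^\flat<d$, which forces $d=\deg c^1$.
\end{proof}

\subsection{Two lattices}

\begin{lemma}\label{lem:injective}
The map $c\mapsto\tilde c^{\,1}$ is injective on $V''_n$. Consequently so is
$c\mapsto c^1$.
\end{lemma}

\begin{proof}
Suppose that $\tilde c^{\,1}=0$. For units $r$ the value $c(r,j)=\alpha(r)$ is
then independent of $j$. Relation \eqref{eq:dist} with $d=M$ and $g=(r,0)$
gives $\alpha(Mr)=M^n\alpha(r)$. Since $M$ has finite order modulo $\ell^a$, we
get $\alpha=0$. Thus $c^1=0$. Applying Proposition~\ref{prop:drop} to all
rational multiples of $c$ gives $c^\flat=0$. For $n\geq2$ this means $c=0$.

For $n=1$ it means that $c$ is supported on $\{0\}\times J$, and it remains to
see that $u_c=0$. For $M\leq4$ this holds by the definition of $V''$. For $M=5$
the function $u_c$ is a multiple of $u$, and $u_c(\ell)=u_c(1)$ by
\eqref{eq:sums}. Since $u(\ell)\neq u(1)$, again $u_c=0$.
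\end{proof}

If $E\subset\Q^\Omega$ is a subspace, then $E\cap\Lambda^\Omega$ is a direct
summand of $\Lambda^\Omega$. Its reduction is a subspace of $\F_\ell^\Omega$ of
dimension $\dim E$. Choose a basis of the reduction compatible with the
filtration by degree, and lift it. This gives a basis of $E$ consisting of
$\Lambda$-valued functions with nonzero reductions, such that the members of any
given degree have linearly independent leading coefficients. Call such a basis
\emph{adapted}.

By Lemma~\ref{lem:injective} we may fix, for each $n$,
\begin{itemize}
\item a basis $\mathcal B'_n$ of $V'_n$ for which the functions $c^1$ form an
adapted basis of their span;
\item a basis $\mathcal B''_n$ of $V''_n$ for which the functions
$\tilde c^{\,1}$ form an adapted basis of their span.
\end{itemize}
For $c\in\mathcal B''_n$ the function $c$ itself need not be $\Lambda$-valued.
Lemma~\ref{lem:commute} will make this harmless.

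\section{The Laplace matrices}\label{sec:matrices}

Consider the polynomial ring
\[
  O=\begin{cases}
     \F_2[z_j:j\in J]/(z_0),&\ell=2,\\
     \F_3[z_j:j\in J]/(z_0,\ z_j-z_{-j}),&\ell=3.
    \end{cases}
\]
Let $b_j$ be the standard basis of $O^J$, and put $\one=\sum_jb_j$ and
$t=\sum_jz_j$. For an even function $u'\colon J\to\Z$ define an $O$-linear
endomorphism of $O^J$ by
\begin{equation}\label{eq:laplace}
  \Delta[u']\,b_j=\sum_{j'}u'(j'-j)\,(z_jb_{j'}-z_{j'}b_j).
\end{equation}
It kills $\one$. Put $A=\Delta[u_\tau]$.

For $M=5$ put also $v(j)=\sum_s\varepsilon^1(s,j)$, $v(z)=\sum_jv(j)z_j$ and
\[
  B=v(z)+\Delta[u].
\]
By \eqref{eq:eps} we have $v(j)=\gamma(j)+\gamma(-j)$ if $\ell=2$, and
$v=\gamma$ if $\ell=3$. Therefore
\begin{equation}\label{eq:v}
  v(z)=t\quad(\ell=2),\qquad v(z)=z_2-z_1\quad(\ell=3).
\end{equation}
\emph{From now on the index $h$ runs over all integers $h\geq0$ if $M=5$. If
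$M\leq4$, it takes only the value $0$, and factors with exponent $h$ are
omitted.}

\begin{proposition}\label{prop:matrices}
Let $w_{hk}\in\F_\ell^J$, $k\geq0$, be vectors, almost all zero, such that
$w_{hk}(0)=0$ for $k\geq1$. If
\begin{equation}\label{eq:relation}
  \sum_{h,k}B^hA^kw_{hk}=0\quad\text{in }O^J,
\end{equation}
then all $w_{hk}$ vanish.
\end{proposition}

\begin{proof}
It suffices to show that every $w_{hk}$ is a multiple of $\one$. Indeed, the
vectors with $k\geq1$ are then zero, which finishes the proof for $M\leq4$. For
$M=5$ the remaining ones vanish because $B^h\one=v(z)^h\one$ and $v(z)$ is a
nonzero linear form. The entries of $A$ and $B$ are linear forms, so we may
assume that $h+k$ has a fixed value $\rho$ in \eqref{eq:relation}.

\emph{The case $M\leq4$.} The relation is $A^\rho w=0$. Let $j_0=1$ if $M=2,3$
and $j_0=2$ if $M=4$. Specialize $z_{j_0}$ to $1$ and the other variables to
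$0$. This is compatible with the relations in $O$. Then
$Ab_j=-u_\tau(j_0-j)b_j$ for $j\neq j_0$, and these eigenvalues are nonzero
modulo $\ell$. Since $A\one=0$, it follows that $w-w(j_0)\one=0$.

\smallskip
For $M=5$ we have $Ab_j=z_j\one-tb_j$. In the free module $O^J/O\one$ the
relation thus becomes
\begin{equation}\label{eq:relation-quotient}
  \sum_{h+k=\rho}(-t)^kB^h\,w_{hk}\equiv0.
\end{equation}

\emph{The case $M=5$, $\ell=3$.} Consider the point
$(z_0,\ldots,z_4)=(0,1,-1,-1,1)$. There $t=0$ and $v(z)=-2$, and $\Delta[u]$
acts by $b_0\mapsto-2b_0$ and
\begin{align*}
  b_1+b_4&\mapsto2b_0+(b_1+b_4)+(b_2+b_3),&
  b_1-b_4&\mapsto(b_1-b_4)+(b_2-b_3),\\
  b_2+b_3&\mapsto-(b_1+b_4)-(b_2+b_3),&
  b_2-b_3&\mapsto-(b_1-b_4)+(b_2-b_3).
\end{align*}
Its characteristic polynomial $Z^2(Z+2)(Z^2-2Z+2)$ takes the value $32$ at
$Z=2$, which is nonzero in $\F_3$. So at this point $B$ is invertible on
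$\F_3^J$, and hence on $\F_3^J/\F_3\one$. Suppose that some $w_{hk}$ is not a
multiple of $\one$, and take the one with $k$ minimal. Divide
\eqref{eq:relation-quotient} by $(-t)^k$, noting that $t=2(z_1+z_2)\neq0$ in
$O$, and specialize to our point. We obtain $B^hw_{hk}\equiv0$, a
contradiction.

\emph{The case $M=5$, $\ell=2$.} Put
$P_j(Z,Z')=\sum_{h,k}w_{hk}(j)Z^kZ'^h$. Then \eqref{eq:relation-quotient} reads
\begin{equation}\label{eq:relation-two}
  \sum_jP_j(t,B)\,b_j\in O\one.
\end{equation}
Fix $0\neq g\in J$, and set all variables except $z_g$ and $z_{2g}$ to zero. Let
$\psi$ be the linear form with $\psi(b_0)=\psi(b_{2g})=1$ that kills the other
$b_j$. Then $\psi(\one)=0$. Formula \eqref{eq:laplace} gives
\[
  \psi\circ\Delta[u]=\kappa\,\psi,\qquad \kappa=u(g)z_g+u(2g)z_{2g}.
\]
Indeed, both sides take the value $\kappa$ on $b_0$ and $b_{2g}$. The left side
takes the value $z_g(u(-g)+u(g))=0$ on $b_g$, and each of the other two basis
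vectors is sent by $\Delta[u]$ to a multiple of itself. Applying $\psi$ to
\eqref{eq:relation-two} and using \eqref{eq:v}, we find
\[
  (P_0+P_{2g})(t,t+\kappa)=0.
\]
Exactly one of $u(g)$ and $u(2g)$ equals $1$. Hence $t=z_g+z_{2g}$ and
$t+\kappa$ are algebraically independent, and $P_{2g}=P_0$. As $g$ was
arbitrary, every $w_{hk}$ is a multiple of $\one$.
\end{proof}

\section{Free generators and their symbols}\label{sec:symbols}

\subsection{Elimination}
Apply (L1) to $V=\Q\tau\oplus V''$. The ideal generated by $V''$ in $\Lie(V)$
is free on $\bigoplus_{k\geq0}\ad_\tau^kV''$. If $M=5$, apply (L1) once more
inside this ideal, to eliminate $\varepsilon$. In both cases we find that
\[
  \mathfrak k=V'\oplus[\Lie(V),\Lie(V)]
\]
is freely generated by the elements
\begin{equation}\label{eq:generators}
  \ad_\varepsilon^h(c)\quad(c\in\mathcal B'_n),
  \qquad
  \ad_\varepsilon^h\ad_\tau^k(c)\quad(c\in\mathcal B''_n,\ k\geq1),
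\end{equation}
where $n\geq1$. For a generator of the first kind put $k=0$ and $f=c$. For one
of the second kind put $f=\tilde c$. By \eqref{eq:theta-X} and
Lemma~\ref{lem:commute}, the image of the generator in $\mathfrak s$ is
\begin{equation}\label{eq:images}
  \ad_{\theta(\varepsilon)}^h\ad_{\theta(\tau)}^kX(f).
\end{equation}
The functions $\tau$ and $\varepsilon$ are integer-valued. By
Proposition~\ref{prop:drop}, the elements \eqref{eq:images} therefore lie in
$\mathfrak f_\Lambda\rtimes\Der(\mathfrak f_\Lambda)$, where
$\mathfrak f_\Lambda$ is the free Lie algebra over $\Lambda$ on the
$y_{m,\omega}$.

We attach to the generator the data $(h,k,m,i,w)$, where $m=n-1$, and where $i$
and $w$ are the degree and the leading coefficient of $f^1$. By the choice of
the bases,
\begin{equation}\label{eq:independent}
  \begin{gathered}
  \text{for fixed $(h,k,m,i)$ the vectors $w$ are linearly independent,}\\
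  \text{and $w(0)=0$ whenever $k\geq1$.}
  \end{gathered}
\end{equation}

\subsection{Symbols}
The Lie algebra $\bar{\mathfrak f}=\mathfrak f_\Lambda/\ell\mathfrak f_\Lambda$
is free on the letters
\[
  Y_{m,i,j}=\sum_{s\in C}\beta_i(s)\,y_{m,(s,j)}
  \qquad(m\geq0,\ 0\leq i\leq e,\ j\in J).
\]
Grade it by giving $Y_{m,i,j}$ the degree $i$, and put
$Y_{m,i}(w)=\sum_jw(j)Y_{m,i,j}$.

\begin{lemma}\label{lem:raise}
For $f\colon\Omega\to\F_\ell$, the derivation $D_m(f)$ raises the degree by at
most $\deg f$.
\end{lemma}

\begin{proof}
Since $\ad_x$ preserves the degree, it suffices to consider
\[
  D_m(f)\,Y_{0,i,j}
  =\sum_{s,s',j'}\beta_i(s)f(s'-s,j'-j)\,[y_{(s,j)},y_{m,(s',j')}].
\]
The polynomial $\binom si\binom{s'-s}{i'}$ is integer-valued of total degree
$i+i'$. It is therefore an integral linear combination of products
$\binom s{i_1}\binom{s'}{i_2}$ with $i_1+i_2\leq i+i'$. Those with $i_1>e$ or
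$i_2>e$ vanish for $0\leq s,s'\leq e$. The assertion follows.
\end{proof}

Say that $(p,D)\in\bar{\mathfrak f}\rtimes\Der(\bar{\mathfrak f})$ has
\emph{order at most $d$} if $p$ has no component of degree greater than $d$,
and $D$ raises the degree by at most $d$. Its \emph{symbol} of order $d$ is the
pair formed by the homogeneous components of degree $d$. Orders add under the
bracket, and the symbol of a bracket is the bracket of the symbols.

Let $\Dtop[u']$ be the component of degree $e$ of $D[u']$. By
Proposition~\ref{prop:drop}, Lemma~\ref{lem:raise} and equations
\eqref{eq:theta-X} and \eqref{eq:top}, the reductions of our elements have the
following orders and symbols:
\[
  \begin{array}{c|c|c}
    \text{element}&\text{order at most}&\text{symbol}\\ \hline
    \theta(\tau)&e&(0,\ \Dtop[u_\tau])\\
    \theta(\varepsilon)&e&(Y_{0,e}(v),\ \Dtop[u])\\
    X(f)&i&(Y_{m,i}(w),\ 0)
  \end{array}
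\]
Hence the reduction of \eqref{eq:images} has order at most $(h+k)e+i$, with
symbol $(S,0)$, where
\begin{equation}\label{eq:symbols}
  S=\bigl(\ad_{Y_{0,e}(v)}+\Dtop[u]\bigr)^h\,\Dtop[u_\tau]^k\,Y_{m,i}(w)
  \in\bar{\mathfrak f}.
\end{equation}

\subsection{Freeness of the symbols}

\begin{proposition}\label{prop:symbols}
The family \eqref{eq:symbols}, indexed by the generators
\eqref{eq:generators}, satisfies no nontrivial Lie relation in
$\bar{\mathfrak f}$.
\end{proposition}

\begin{proof}
We use abelianized Fox derivatives. Let $\lambda\colon\bar{\mathfrak f}\to O$ be
the linear map that kills all brackets, sends $y_{0,(s,j)}$ to $z_j$, and kills
$y_{m,\omega}$ for $m\geq1$. By \eqref{eq:top}, it sends $Y_{0,e,j}$ to $z_j$
and kills the other $Y_{m,i,j}$. Let $\mathcal M=\bigoplus_{m,i}O^J$. There is
a unique linear map $\partial\colon\bar{\mathfrak f}\to\mathcal M$ that sends
$Y_{m,i,j}$ to the vector $b_j$ of the summand $(m,i)$ and satisfies
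\begin{equation}\label{eq:fox}
  \partial[p,p']=\lambda(p)\,\partial p'-\lambda(p')\,\partial p.
\end{equation}
Indeed, this says that $(\lambda,\partial)$ is a homomorphism to the Lie
algebra $O\ltimes\mathcal M$. Put $I=\ker\lambda$. Then $\partial$ kills
$[I,I]$. By (L2) it suffices to show that the elements $S$ lie in $I$ and that
the $\partial S$ are linearly independent over $\F_\ell$.

We first check that $\Dtop[u_\tau]^kY_{m,i}(w)\in I$, which implies $S\in I$.
This is clear unless $k=0$ and $(m,i)=(0,e)$. In that case
$w(j)=\sum_sc^1(s,j)$ for some $c\in V'_1$. The second equation in
\eqref{eq:sums} shows, for $j\neq0$, that $w(j)=0$ if $\ell=2$, and that
$w(j)+w(-j)=0$ if $\ell=3$. In both cases $\sum_jw(j)z_j=0$ by the definition
of $O$.

Next we claim that
\begin{equation}\label{eq:intertwine}
  \partial\circ D[u']=\Delta[u']\circ\partial,
\end{equation}
where $\Delta[u']$ acts on each summand of $\mathcal M$. Applying $\ad_x^m$ to
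\eqref{eq:Du} and using \eqref{eq:fox} gives
\[
  \partial D[u']\,y_{m,(s,j)}
  =\sum_{j'}u'(j'-j)
   \bigl(z_j\,\partial y_{m,(s,j')}-z_{j'}\,\partial y_{m,(s,j)}\bigr).
\]
Multiplying by $\beta_i(s)$ and summing over $s$ proves \eqref{eq:intertwine}
on $Y_{m,i,j}$. It extends to brackets by \eqref{eq:fox}, since
$\lambda\circ D[u']=0$.

Give the variables $z_j$ the degree $e$, and the basis vectors of the summand
$(m,i)$ the degree $i$. Then $\partial$ preserves the degree and $\Delta[u']$
is homogeneous of degree $e$. So \eqref{eq:intertwine} also holds with
$\Dtop[u']$ in place of $D[u']$. Finally,
$\partial[Y_{0,e}(v),p]=v(z)\,\partial p$ for $p\in I$. Altogether,
\[
  \partial S=B^hA^kw\quad\text{in the summand }(m,i).
\]
These vectors are linearly independent by \eqref{eq:independent} and
Proposition~\ref{prop:matrices}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

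\begin{proof}[Proof of Theorem~\ref{thm:free}]
The map $\Lie(V)\to\mathfrak g$ takes bracket length to depth and is injective
on $V$. Its kernel therefore lies in $\mathfrak k$. Suppose that the kernel
contains a nonzero element, and write it as a Lie polynomial $R$ in the free
generators \eqref{eq:generators}. After rescaling, $R$ lies in the free Lie
algebra over $\Lambda$ on these generators and has nonzero reduction $\bar R$.

Give the generator with data $(h,k,m,i,w)$ the degree $(h+k)e+i$, and let
$\bar R_d$ be the nonzero homogeneous component of $\bar R$ of largest degree.
The reductions of the elements \eqref{eq:images} satisfy the relation $\bar R$.
Taking symbols of order $d$, we see that the elements \eqref{eq:symbols} satisfy
the relation $\bar R_d$. This contradicts Proposition~\ref{prop:symbols}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:DG} we can identify $\mathfrak u_N$ with $\Lie(V)$ in such
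a way that $\iota(c)\equiv c$ modulo depth at least two, for all $c\in V$. Let
$0\neq\xi\in\mathfrak u_N$, and let $\xi_d$ be its nonzero component of smallest
bracket length $d$. The component of $\iota(\xi)$ of depth $d$ is the image of
$\xi_d$ under the map of Theorem~\ref{thm:free}, so it is nonzero. Hence $\iota$
is injective, and $U_N$ acts faithfully on the fundamental groupoid. On the
associated graded for the weight filtration, $U_N$ acts trivially and $\Gm$
acts faithfully. So $\Gm\ltimes U_N$ acts faithfully, which is $P(N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periods}]
Let $\mathcal H$ be the graded ring of effective motivic periods of $\MT_N$.
The motivic $2\pi i$ is a nonzerodivisor of weight one, and the quotient by it
is $\mathcal O(U_N)$, see \cite{DG,Glanois,Hirose}. By the shuffle product, the
motivic cyclotomic multiple zeta values span a graded subalgebra $\mathcal Z$,
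which also contains their shuffle regularizations. It contains the motivic
$2\pi i$, a rational multiple of the difference of the motivic logarithms of
$1-\zeta$ and $1-\zeta^{-1}$, where $\zeta=\exp(2\pi i/N)$.

The image of $\mathcal Z$ in $\mathcal O(U_N)$ is spanned by the coefficients
of the orbit map of the canonical path. Their differentials at the identity are
the coefficients of $\iota$. Since $\iota$ is injective, they span the
indecomposables of $\mathcal O(U_N)$. Induction on the weight gives
$\mathcal Z=\mathcal H$. With $\nu(N)=2$, Theorem~\ref{thm:DG} shows that the
Hilbert series of $\mathcal H$ is the inverse of
\[
  (1-X)\Bigl(1-X-\frac{\varphi(N)}2\,\frac X{1-X}\Bigr)
  =1-\Bigl(\frac{\varphi(N)}2+2\Bigr)X+X^2.
\]
Finally, a prime $p\mid N$ is the product of the numbers $1-\zeta$ with
$1\neq\zeta\in\mu_p$. The base change of a mixed Tate motive over $\Z[1/N]$
therefore lies in $\MT_N$, and the last assertion follows by applying the
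period map.
\end{proof}

\begin{remark}\label{rem:failure}
Goncharov's obstruction in weight two \cite{Goncharov} persists at some
composite levels; see \cite{Hirose} for a study of this weight. Let
$N=\ell^ap$ with $p\geq5$ prime, and suppose that $\ell$ and $-1$ generate a
proper subgroup $H$ of $(\Z/p)^\times$. Examples are $(\ell,p)=(2,17)$ and
$(3,13)$. The indicator functions $\tau$ of $\{0\}\times(\Z/p)^\times$ and $c$
of $\{0\}\times H$ are linearly independent elements of $V_1$. With
$\Sigma=\sum_{pg=0}y_g$ we have $\tau=\Sigma-y_0$, $D_\tau(c)=[c,\Sigma]$ and
$D_c(\tau)=-[y_0,c]$. Hence $\{\tau,c\}=0$, and $P(N)$ fails.
\end{remark}

\end{document}
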